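\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\title[Degree three $L$-functions beyond the large sieve]{Lindel\"of on average for degree three $L$-functions beyond the large sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
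\begin{abstract}
For a Hecke--Maa\ss\ cusp form $F$ on $\mathrm{SL}(3,\bz)$ we prove
$$\sum_{q\le Q}\ \sumstar_{\chi\bmod q}\int_{-T}^{T}|L(F\otimes\chi,1/2+it)|^2\,dt\ll_{F,\varepsilon}\big(Q^2T+(QT)^{7/5}\big)^{1+\varepsilon}.$$
This is the Lindel\"of hypothesis on average for $T\le Q^{3/2}$, whereas the large sieve stops at $T=Q$. We deduce the conjectured $t$-aspect second moment bound for almost all twists of conductor up to $T^{2/3}$, a hybrid subconvex bound, and a zero density estimate. The main new input is an $L^4$ bound for unipotent averages on $\mathrm{SL}(3,\bz)\backslash\mathrm{SL}(3,\br)$.
\end{abstract}
\maketitle

\section{Introduction}
Fix a Hecke--Maa\ss\ cusp form $F$ for $\mathrm{SL}(3,\bz)$, with Fourier coefficients $A(l,m)$ and $A(1,1)=1$. For a primitive Dirichlet character $\chi$ put
$$L(F\otimes\chi,s)=\sum_{m\ge1}A(1,m)\chi(m)m^{-s}\qquad(\Re s>1).$$
We study the second moment
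\begin{equation}
M_F(Q,T)=\sum_{q\le Q}\ \sumstar_{\chi\bmod q}\int_{-T}^{T}|L(F\otimes\chi,1/2+it)|^2\,dt,
\end{equation}
where the star restricts the sum to primitive characters. The Lindel\"of hypothesis predicts $M_F(Q,T)\ll(Q^2T)^{1+\varepsilon}$. The approximate functional equation and Gallagher's large sieve \cite{Ga} give
\begin{equation}\label{trivial}
M_F(Q,T)\ll\big(Q^2T+(QT)^{3/2}\big)^{1+\varepsilon}.
\end{equation}
This matches the prediction only when $T\le Q$. For $T\ge Q$ it has the strength of the convexity bound, so the predicted estimate in any larger range implies subconvexity. We prove it for $T\le Q^{3/2}$.

\begin{thm}\label{main}
For all $Q,T\ge1$ we have
\begin{equation}
M_F(Q,T)\ll_{F,\varepsilon}\big(Q^2T+(QT)^{7/5}\big)^{1+\varepsilon}.
\end{equation}
In particular $M_F(Q,T)\ll_{F,\varepsilon}(Q^2T)^{1+\varepsilon}$ whenever $Q\ge T^{2/3}$.
\end{thm}

The Eisenstein counterpart of $M_F(Q,T)$ is the sixth moment of Dirichlet $L$-functions. When $Q=1$ it is the sixth moment of the zeta function. There Heath-Brown's twelfth moment \cite{Hb1} gives the exponent $5/4$, which de Faveri and Pandey \cite{dFP} have recently lowered to $37/30$. When $T$ is bounded, Huxley \cite{Hx} obtained the correct order of magnitude from the large sieve. Conrey, Iwaniec and Soundararajan \cite{CIS} refined this to an asymptotic formula, and Chandee, Li, Matom\"aki and Radziwi\l\l\ \cite{CLMR} removed the integration over $t$.

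For cusp forms, an analogue of the formula in \cite{CIS} is due to Conrey, Kwan, Lin and Turnage-Butterbaugh (see the introduction of \cite{CL}). In the opposite case $Q=1$, Pal \cite{Pa} was the first to improve on \eqref{trivial}, following work of Aggarwal, Leung and Munshi \cite{ALM} on short intervals. Pal's exponent $3/2-3/32$ was lowered to $4/3$ by Dasgupta, Leung and Young \cite{DLY}. These bounds save a power but do not reach the predicted size.

At $Q=1$, Theorem \ref{main} gives the exponent $7/5$. This contains the theorem of \cite{Pa} but is weaker than that of \cite{DLY}, so we do not improve the best bound for a single $L$-function. What we gain is a bound of the predicted size in a family whose height is a larger power than its conductor. We prove only an upper bound, and cuspidality is needed.

We use neither the delta method nor the Voronoi formula. We bound the moment by the mean square, along a closed unipotent orbit, of a high-frequency vector in the representation generated by $F$. Unipotent periods were applied to sums of $\mathrm{GL}(3)$ coefficients by Miller \cite{Mi}. Our way of choosing the vector and thickening the orbit is in the spirit of Bernstein and Reznikov \cite{BR} and of Venkatesh \cite{Ve}.

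The saving over \eqref{trivial} comes from a bound for the $L^4$ norm of this vector (Proposition \ref{L4}). If the bound failed, a limit along record values, as in the method of P\'olya peaks, would produce a positive measure on the space of cubic polynomials. This measure would be invariant under translation of the variable and equal to its own Fourier transform. The latter property is a form of the classical self-duality of the squared ambiguity function. We rule out such a measure by alternating duality with positivity, a scheme that recalls Heath-Brown's quadratic large sieve \cite{Hb2} and Huang's count of rational points near hypersurfaces \cite{Hu}.

\subsection{Applications}
\subsubsection{Second moment of almost all twists}
The bound $T^{1+\varepsilon}$ is expected for the second moment of each twist. By \eqref{trivial} it holds for almost all characters of conductor up to $T$. We can use much smaller conductors.
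\begin{cor}\label{cor1}
Let $Q=T^{2/3}$. For all but $O_{F,\varepsilon}(Q^{2-\varepsilon})$ primitive characters $\chi$ of conductor at most $Q$,
$$\int_{-T}^T|L(F\otimes\chi,1/2+it)|^2\,dt\le T^{1+\varepsilon}.$$
\end{cor}

\subsubsection{A single modulus}
The next statement needs no assumption on the factorization of $q$.
\begin{cor}\label{cor2}
If $q\le T^{2/3}$, then
$$\sumstar_{\chi\bmod q}\int_{-T}^T|L(F\otimes\chi,1/2+it)|^2\,dt\ll_{F,\varepsilon}(qT)^{7/5+\varepsilon}.$$
If $\chi$ is primitive of conductor $q\le|t|^{2/3}$, then $L(F\otimes\chi,1/2+it)\ll_{F,\varepsilon}(q|t|)^{7/10+\varepsilon}$.
\end{cor}

\subsubsection{Zero density estimate}
Let $N(\sigma,T,\chi)$ count the zeros of $L(F\otimes\chi,s)$ with $\Re s\ge\sigma$ and $|\Im s|\le T$.
\begin{cor}\label{cor3}
For $1\le T\le Q^{3/2}$ and $1/2\le\sigma\le1$,
$$\sum_{q\le Q}\ \sumstar_{\chi\bmod q}N(\sigma,T,\chi)\ll_{F,\varepsilon}(Q^2T)^{\frac{4(1-\sigma)}{3-2\sigma}+\varepsilon}.$$
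\end{cor}
The exponent is less than $1$ for every $\sigma>1/2$. Hence almost all zeros in this family lie arbitrarily close to the critical line.

\subsection{Notations}
We write $e(x)=e^{2\pi ix}$. Implied constants may depend on $F$, on $\varepsilon$ and on fixed test functions, and $\varepsilon$ may change from line to line. A quantity is negligible if it is $O_j(T^{-j})$ for every $j$. Throughout, $C=QT$.

Put $G=\mathrm{SL}(3,\br)$, $\Gamma=\mathrm{SL}(3,\bz)$ and $\cX=\Gamma\backslash G$. The norms $\|\cdot\|_p$ refer to the invariant probability measure on $\cX$. We write $\pi(g)$ for right translation, and the Lie algebra acts by the corresponding derivatives. Let $\mathsf A$ be the group of positive diagonal matrices $a=\diag(a_1,a_2,a_3)$ in $G$, and let
$$u(x,y,z)=\begin{pmatrix}1&x&z\\0&1&y\\0&0&1\end{pmatrix},\qquad v=\begin{pmatrix}1&0&0\\v_1&1&0\\v_3&v_2&1\end{pmatrix}.$$
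The matrices $u(x,y,z)$ form the group $U$. For $\Psi$ on $\cX$ put $\Psi_U(g)=\int_{U(\bz)\backslash U}\Psi(ug)\,du$. In terms of the elementary matrices $E_{ij}$, we use the following basis of the Lie algebra:
\begin{gather*}
X=E_{12}-E_{23},\quad X'=E_{12}+E_{23},\quad Z=E_{13},\quad H=\diag(1,-2,1),\\
Y=E_{21}+E_{32},\quad Y'=E_{21}-E_{32},\quad Z'=E_{31},\quad H'=\diag(1,0,-1).
\end{gather*}

\section{Sketch of the proof}
Consider only Dirichlet polynomials of the maximal length $N=C^{3/2}$. We fix a smooth vector $\phi$ in the representation generated by $F$. We restrict it to a closed orbit of the Heisenberg group $U$ on which the centre $\exp(\br Z)$ has period $C$. The Fourier coefficient of central frequency $q$ then encodes the twists of $F$ modulo $q$ at height $C/q$.

The frequencies $q\asymp Q$ survive an average along $Z$ of any length $R^3\le T$. We also average along $X$ over a length $R$, and put
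$$\Phi_R=R^{-2}\int_{|x|\le R}\int_{|z|\le R^3}\pi(\exp(xX+zZ))\phi\,dz\,dx,$$
with smooth weights understood. The second average keeps only a proportion $1/R$ of the mass. The rest is recovered by moving the orbit through a bounded piece of $\mathsf A$. In Section \ref{S9} we obtain, roughly,
$$M_F(Q,T)\ll\frac{C^2}{R^3}\times\big(\text{mean of }|\Phi_R|^2\text{ on these orbits}\big).$$

The mean of $|\Phi_R|^2$ on all of $\cX$ is bounded (Section \ref{S5}). Moreover $\Phi_R$ varies slowly across a certain box transverse to the orbits, so the orbits may be thickened. By the theory of Eisenstein series, the density of the thickened orbits differs from $1$ by about $R^4/C$ in $L^2(\cX)$ (Section \ref{S8}). Cauchy's inequality gives
$$M_F(Q,T)\ll\frac{C^2}{R^3}\Big(1+\frac{R^4}{C}\|\Phi_R\|_4^2\Big).$$

The trivial estimate $\|\Phi_R\|_4^2\le\|\Phi_R\|_\infty\|\Phi_R\|_2\ll R^2$ allows $R^6\le C$, and this reproduces \eqref{trivial}. In Sections \ref{S6} and \ref{S7} we prove $\|\Phi_R\|_4^2\ll R^{1+\varepsilon}$, which allows $R^5\le C$. The choice $R^3=\min(T,C^{3/5})$ gives Theorem \ref{main}. A bound $\|\Phi_R\|_4\ll R^\varepsilon$, which we cannot prove, would extend the sharp range to $Q\ge T^{1/3}$.

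\section{Proof of the Corollaries}
\subsection{Proof of Corollary \ref{cor1}}
Theorem \ref{main} gives $M_F(Q,T)\ll Q^2T^{1+\varepsilon/3}$. So the number of exceptions is $O(Q^2T^{-2\varepsilon/3})=O(Q^{2-\varepsilon})$.\qed

\subsection{Proof of Corollary \ref{cor2}}
Take $Q=q$, so that $Q^2T\le(QT)^{7/5}$. The first bound follows from Theorem \ref{main} by positivity. The second follows in the same way from Lemma \ref{afe} and Proposition \ref{poly}, with $T=|t|$.\qed

\subsection{Proof of Corollary \ref{cor3}}
We use the zero detection method of \cite[Chapter 12]{Mo}, and may assume $\sigma\ge1/2+\varepsilon$. Put $x=Q^2T$ and $y=x^{2/(3-2\sigma)}$. Let $P(s,\chi)$ be the Dirichlet series of $1/L(F\otimes\chi,s)$ truncated at $x$, and write $L(F\otimes\chi,s)P(s,\chi)=\sum b_n\chi(n)n^{-s}$. Then $b_1=1$ and $b_n=0$ for $1<n\le x$. By \eqref{RS} and the divisor bound, both the $b_n$ and the coefficients of $P$ have mean square $O(n^\varepsilon)$.

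Each zero $\rho$ under consideration satisfies one of
$$\Big|\sum_{x<n\le y^{1+\varepsilon}}\frac{b_n\chi(n)}{n^{\rho}}e^{-n/y}\Big|\gg1,\qquad\int_{|t-\Im\rho|\le x^\varepsilon}|L(F\otimes\chi,\tfrac12+it)P(\tfrac12+it,\chi)|\,dt\gg y^{\sigma-1/2}.$$
By the large sieve there are $O(y^{2-2\sigma+\varepsilon})$ zeros of the first kind. By Cauchy's inequality, Theorem \ref{main} and the large sieve for $P$, there are $O(x^{1+\varepsilon}y^{1/2-\sigma})$ of the second kind. With our choice of $y$, both bounds have the required size.\qed

\section{Preliminaries}
\subsection{$\mathrm{SL}(3,\bz)$ Maass forms}
Rankin--Selberg theory gives
\begin{equation}\label{RS}
\sum_{m\le x}|A(1,m)|^2\ll x^{1+\varepsilon}.
\end{equation}
Let $\phi$ be a smooth vector in the subrepresentation of $L^2(\cX)$ generated by $F$. Since $F$ is cuspidal, $\phi$ and all its derivatives are bounded. Its Whittaker function $W_\phi$ satisfies $W_\phi(u(x,y,z)g)=e(x+y)W_\phi(g)$. We extend $W_\phi$ to $\mathrm{GL}(3,\br)$ so that it is invariant under scalars. The Fourier expansion (see \cite{Gf,JS}) reads
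\begin{equation}\label{fourier}
\phi(g)=\sum_{\gamma}\sum_{l\ge1}\sum_{m\ne0}\frac{A(l,|m|)}{l|m|}W_\phi\big(\diag(lm,l,1)\diag(\gamma,1)g\big).
\end{equation}
Here $\gamma$ runs over $\mathrm{SL}(2,\bz)$ modulo upper unipotent matrices on the left. We need the following property of the Kirillov model \cite[(3.8)]{JS}, \cite[Proposition 5]{Ja}.

\begin{lemma}\label{kirillov}
Let $W$ be a smooth function on $\mathrm{GL}(2,\br)$ with $W\left(\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)h\right)=e(x)W(h)$, compactly supported modulo upper unipotent matrices. Then there is a smooth vector $\phi$ with $W_\phi(\diag(h,1))=W(h)$.
\end{lemma}

\subsection{Approximate functional equation and large sieve}
For $V\in C_c^\infty([1/2,2])$ put
$$D_N(\chi,t)=\sum_mA(1,m)\chi(m)m^{-it}V\Big(\frac mN\Big),\qquad\cM(N)=\frac1N\sum_{Q\le q\le2Q}\ \sumstar_{\chi\bmod q}\int_{T/2}^{3T}|D_N(\chi,t)|^2dt.$$

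\begin{lemma}\label{afe}
Let $T\ge\max(Q,2)$ and $T\le t\le2T$, and let $\chi$ be primitive of conductor at most $2Q$. For some $V$ depending only on $\varepsilon$,
$$|L(F\otimes\chi,1/2+it)|^2\ll C^\varepsilon\Big(1+\sum_{N}\frac1N\int_{T/2}^{3T}e^{-|t-t'|}|D_N(\chi,t')|^2\,dt'\Big),$$
where $N$ runs over the powers of $2$ up to $C^{3/2+\varepsilon}$.
\end{lemma}

This is \cite[Theorem 5.3, Proposition 5.4]{IK}. One makes a smooth dyadic partition, writes the cutoff as a Mellin integral on the line with real part $\varepsilon$, and applies Cauchy's inequality. The large sieve \cite{Ga} and \eqref{RS} give
\begin{equation}\label{LS}
\cM(N)\ll(Q^2T+N)N^\varepsilon.
\end{equation}

\subsection{Eisenstein series}\label{S4.3}
The following facts are due to Langlands \cite{La}; see also \cite{MW}.

For a unitary character $a\mapsto a^\lambda$ of $\mathsf A$, let $\ff$ lie in the spherical principal series. Thus $\ff(uag)=(a_1/a_3)a^\lambda\ff(g)$, and the unitary norm is $\|\ff\|^2=\int|\ff(v)|^2dv$. The minimal parabolic Eisenstein series has constant term
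\begin{equation}\label{ct1}
E(\ff,\lambda)_U(av)=\frac{a_1}{a_3}\sum_{w\in S_3}a^{w\lambda}\ff_w(v),\qquad\|\ff_w\|=\|\ff\|.
\end{equation}

For $\Re s=3/2$, let $\ff$ instead be an even function on $\br^3\setminus\{0\}$, homogeneous of degree $-s$. Its invariant norm is $\|\ff\|^2=\iint|\ff(p,q,1)|^2dp\,dq$. The degenerate Eisenstein series $E_0(\ff,s)$ is the continuation of $\frac12\sum\ff(\mathbf ng)$, summed over primitive $\mathbf n\in\bz^3$. Sorting $\mathbf n$ by its first non-zero coordinate gives
\begin{equation}\label{ct2}
E_0(\ff,s)_U(g)=\ff((0,0,1)g)+\frac{\zeta(s-1)}{\zeta(s)}\int_\br\ff((0,1,y)g)\,dy+\ff^*((1,0,0)\,{}^tg^{-1}).
\end{equation}
Here $\ff^*$ is homogeneous of degree $s-3$, and $\|\ff^*\|=\|\ff\|$.

\begin{lemma}\label{parseval}
Let $\Theta(g)=\sum_{\gamma\in U(\bz)\backslash\Gamma}\vartheta(\gamma g)$, with $\vartheta$ bounded and compactly supported on $U\backslash G$. Then
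$$\Big\|\Theta-\int_\cX\Theta\Big\|_2^2\ll\int_{\Re\lambda=0}\sup_{\|\ff\|=1}|\langle E(\ff,\lambda),\Theta\rangle|^2|d\lambda|+\int_{\Re s=3/2}\sup_{\|\ff\|=1}|\langle E_0(\ff,s),\Theta\rangle|^2|ds|,$$
where the suprema are over $\mathrm{SO}(3)$-finite $\ff$.
\end{lemma}

This is Parseval's formula on $\cX$. The cusp forms and the series induced from $\mathrm{GL}(2)$ cusp forms do not appear, because their constant terms along $U$ vanish.

\section{Unipotent averages}\label{S5}
Let $\cV$ be the space of smooth functions on $\cX$ all of whose derivatives are bounded. For $\omega\in C_c^\infty(0,\infty)$, written as $\omega(r)=\int\hat\omega(s)e^{isr}ds$, put
$$\omega(-iX')=\int\hat\omega(s)\pi(e^{sX'})\,ds.$$
This operator has norm at most $\|\hat\omega\|_{L^1}$ on $L^\infty(\cX)$. For $W$ in the Lie algebra, $\mathrm{Ad}(e^{-sX'})W$ is a polynomial of degree at most $4$ in $s$. Therefore
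\begin{equation}\label{commomega}
W\omega(-iX')=\sum_{j=0}^4\omega^{(j)}(-iX')W_j
\end{equation}
with $W_j$ in the complexified Lie algebra.

Let $\cV_0$ be the span of the functions $\omega(-iX')\varphi$ with $\varphi\in\cV$. It is stable under the Lie algebra by \eqref{commomega}. Dividing $\omega(r)$ by $ir$ shows that $X'\cV_0=\cV_0$. All our estimates for $\omega(-iX')\varphi$ are uniform when $\omega$ is fixed and $\varphi$ stays in a bounded subset of $\cV$.

The elements $X$ and $Z$ commute. For $R\ge1$, a Schwartz function $f$ on $\br^2$ and $\varphi\in\cV$, define
\begin{equation}
\Phi_R[f;\varphi]=R^{-2}\iint f\Big(\frac xR,\frac z{R^3}\Big)\pi(e^{xX+zZ})\varphi\,dx\,dz.
\end{equation}
Trivially
\begin{equation}\label{sup}
\|\Phi_R[f;\varphi]\|_\infty\le R^2\|f\|_{L^1}\|\varphi\|_\infty.
\end{equation}
Translating $f$ has the effect of a right translation on $\Phi_R[f;\varphi]$.

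\subsection{Derivatives}
Let $\cR$ denote any finite sum $\sum_jc_j(R)\Phi_R[P_jf;W_j\varphi]$ of the following kind. The $c_j$ are bounded. The $P_j$ are differential operators of order at most one with polynomial coefficients. Each $W_j$ is the identity or a basis element. None of these depends on $f$ or $\varphi$.

\begin{lemma}\label{deriv}
Write $\Phi=\Phi_R[f;\varphi]$. Then $H'\Phi=\cR$, $R^{-3}Z'\Phi=\cR$, and
\begin{align}
R^{-1}H\Phi&=3\Phi_R[xf;X'\varphi]+R^{-1}\cR,\label{dH}\\
R^{-3}Y'\Phi&=\Phi_R[zf;X'\varphi]+R^{-1}\cR,\label{dY'}\\
R^{-2}Y\Phi&=\Phi_R[z\partial_xf;\varphi]-\tfrac32\Phi_R[x^2f;X'\varphi]+R^{-1}\cR.\label{dY}
\end{align}
\end{lemma}

\begin{proof}
With $c=e^{xX+zZ}$ we have $W\pi(c)=\pi(c)\mathrm{Ad}(c^{-1})W$. The non-zero brackets with $X$ and $Z$ are
\begin{gather*}
[X,X']=2Z,\quad[X,H]=-3X',\quad[X,H']=-X,\\
[X,Y]=H,\quad[X,Y']=H',\quad[X,Z']=-Y,\\
[Z,H']=-2Z,\quad[Z,Y]=X,\quad[Z,Y']=-X',\quad[Z,Z']=H'.
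\end{gather*}
Hence $\mathrm{Ad}(c^{-1})$ acts by
\begin{align*}
H&\mapsto H+3xX'-3x^2Z,\\
H'&\mapsto H'+xX+2zZ,\\
Y&\mapsto Y-xH-zX-\tfrac32x^2X'+x^3Z,\\
Y'&\mapsto Y'-xH'+zX'-\tfrac12x^2X-2xzZ,\\
Z'&\mapsto Z'+xY-zH'-\tfrac12x^2H-xzX-z^2Z-\tfrac12x^3X'+\tfrac14x^4Z.
\end{align*}
A monomial $x^iz^jW$ contributes $R^{i+3j}\Phi_R[x^iz^jf;W\varphi]$. Integration by parts gives
$$\Phi_R[f;X\varphi]=-R^{-1}\Phi_R[\partial_xf;\varphi],\qquad\Phi_R[f;Z\varphi]=-R^{-3}\Phi_R[\partial_zf;\varphi].$$
The lemma follows on collecting powers of $R$.
\end{proof}

\subsection{The $L^2$ norm}
\begin{lemma}\label{L2}
For $\varphi\in\cV_0$ we have $\|\Phi_R[f;\varphi]\|_2\ll1$.
\end{lemma}

\begin{proof}
For $\varphi,\varphi'\in\cV_0$ put
$$I_R(f,\varphi,\varphi')=R^2\langle\Phi_R[f;\varphi],\varphi'\rangle=\iint f\Big(\frac xR,\frac z{R^3}\Big)\langle\pi(e^{xX+zZ})\varphi,\varphi'\rangle\,dx\,dz.$$
We have $\|\Phi_R[f;\varphi]\|_2^2=I_R(f*f^*,\varphi,\varphi)$ with $f^*(p)=\overline{f(-p)}$. So it suffices to bound $I_R$.

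Suppose that $I_R\ll R^j$ for all choices of the data. This is true for $j=9/2$. Pair \eqref{dH} and \eqref{dY'} with $\varphi'$, and move the derivative on the left onto $\varphi'$. Since $X'\cV_0=\cV_0$, we find that $I_R(xf,\cdot,\cdot)$ and $I_R(zf,\cdot,\cdot)$ are $O(R^{j-1})$ for all data. Consequently
$$R\,\partial_RI_R(f,\varphi,\varphi')=-I_R(x\partial_xf+3z\partial_zf,\varphi,\varphi')\ll R^{j-1}.$$
For $j\ne1$ this gives $I_R\ll1+R^{j-1}$. Five iterations finish the proof.
\end{proof}

\section{Self-dual measures on cubic polynomials}\label{S6}
Fix $r>0$. Let $(\sigma_y)_{y\in\br}$ be the flow on $\br^4$ defined by
\begin{equation}\label{flow}
\dot\zeta_0=-\zeta_1,\qquad\dot\zeta_1=-3r\zeta_2,\qquad\dot\zeta_2=\zeta_3,\qquad\dot\zeta_3=0.
\end{equation}
Along an orbit, $\zeta_0$ is a polynomial of degree at most $3$ in $y$, and its $j$-th derivative is a fixed non-zero multiple of $\zeta_j$. For a positive tempered measure $\nu$ on $\br^4$ and $w\in(0,\infty)^4$ put
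$$\mu(w_0,w_1,w_2,w_3)=\int\exp\Big(-\frac12\sum_{j=0}^3\frac{\zeta_j^2}{w_j^2}\Big)d\nu(\zeta).$$

\begin{lemma}\label{measure}
Suppose that $\nu$ is invariant under the flow, that
\begin{equation}\label{selfdual}
\mu(w_0,w_1,w_2,w_3)=w_0w_1w_2w_3\,\mu(w_3^{-1},w_2^{-1},w_1^{-1},w_0^{-1})
\end{equation}
for all $w$, and that for some $\alpha>0$
\begin{equation}\label{decay}
\mu(k^3,k,k^{-1},k^{-3})\ll k^{-2-2\alpha}\qquad(k\ge1).
\end{equation}
Then $\nu=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: boxes.} The function $\mu$ increases in each variable. By \eqref{selfdual}, $\mu(w)/w_j$ decreases in $w_j$. So shrinking one variable by a factor $n$ loses at most a factor $n$.

Let $[w]$ be the box $|\zeta_j|\le w_j$. Splitting the integral at the boundary of $[4w]$ gives
$$\mu(w)\le\nu([4w])+e^{-6}\mu(2w)\le\nu([4w])+\tfrac12\mu(w).$$
Since $\mu(w)\le4^4\mu(w/4)$, it follows that $\mu(w)\asymp\nu([w])$.

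Put
$$B(\lambda,\ell)=\{|\zeta_j|\le\lambda\ell^{-j}\text{ for }0\le j\le3\},\qquad M(\lambda,\ell)=\nu(B(\lambda,\ell)).$$
We always write $\lambda=\Lambda\ell^{3/2}$, and we set $\cF(\Lambda,\ell)=\ell\Lambda^{-2}M(\lambda,\ell)$. Our hypotheses become
\begin{equation}\label{hyp}
\cF(\Lambda,\ell)\asymp\cF(\Lambda^{-1},\ell),\qquad M(\ell^{3/2},\ell)\ll\ell^{-1-\alpha}\quad(\ell\ge1).
\end{equation}

\emph{Step 2: the flow.} For $s=1,2,4,\dots$ put $E_s=B(\lambda,s\ell)\setminus B(\lambda,2s\ell)$. On $E_s$ we have $|\zeta_0|\le\lambda$, and $|\zeta_j|>\lambda(2s\ell)^{-j}$ for some $j\ge1$. Along an orbit, each of the latter conditions defines $O(1)$ intervals. By van der Corput's sublevel set estimate, every orbit therefore spends time $O(s\ell)$ in $E_s$.

Suppose that $E\subset E_s$ and that $\sigma_yE\subset B$ for $0\le y\le L$, where $L=ts\ell$. By invariance,
\begin{equation}\label{dwell}
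\nu(E)=\frac1L\int_B\operatorname{meas}\{y\in[0,L]:\sigma_{-y}\zeta\in E\}\,d\nu(\zeta)\ll t^{-1}\nu(B).
\end{equation}

\emph{Step 3: an a priori bound.} Let $\Lambda\le1\le\ell$. Take $t=s\Lambda^{-2/3}$, so that $\lambda t^3=L^{3/2}$. For $0\le y\le L$ we have $\sigma_yE_s\subset B(O(\lambda t^3),L)$. By \eqref{hyp} and \eqref{dwell},
$$\nu(E_s)\ll t^{-1}L^{-1-\alpha}\le s^{-3}\Lambda^{4/3}\ell^{-1-\alpha}.$$
The sets $E_s$ cover $B(\lambda,\ell)$ apart from a segment of the $\zeta_0$-axis. This segment lies in $B(L^{3/2},L)$ for all large $L$, so it has measure zero. Summing over $s$, we get
\begin{equation}\label{apriori}
\cF(\Lambda,\ell)\ll\Lambda^{-2/3}\ell^{-\alpha}\qquad(\Lambda\le1\le\ell).
\end{equation}

\emph{Step 4: a recursion.} Let $n$ be a power of $8$. From now on, implied constants do not depend on $n$. By Step 1,
$$M(\lambda,\ell)\ll n\,\nu(B'),\qquad B'=B(\lambda,\ell)\cap\{|\zeta_3|\le\lambda n^{-1}\ell^{-3}\}.$$
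The set $B'$ is covered by $B(\lambda,n^{1/3}\ell)$ and the sets $E_s\cap B'$ with $s<n^{1/3}$.

For such $s$ take $t=n/s^3$, so that $L=n\ell/s^2$. On $E_s\cap B'$ we have $|\zeta_3|\le\lambda t^{-1}(s\ell)^{-3}$. Hence $\sigma_y(E_s\cap B')\subset B(O(\lambda t^2),L)$ for $0\le y\le L$. By \eqref{dwell},
$$M(\lambda,\ell)\ll\sum_{s\le n^{1/3}}s^3M(\lambda n^2s^{-6},\ell ns^{-2}),$$
where the term $s=n^{1/3}$ accounts for $B(\lambda,n^{1/3}\ell)$. In terms of $\cF$ this reads
\begin{equation}\label{recursion}
\cF(\Lambda,\ell)\ll\sum_{s\le n^{1/3}}s^{-1}\cF(\Lambda n^{1/2}s^{-3},\ell ns^{-2}).
\end{equation}

\emph{Step 5: conclusion.} By \eqref{apriori}, the quantity
$$S=\sup_{\Lambda\le1\le\ell}\cF(\Lambda,\ell)\,\ell^\alpha\min(1,\Lambda n^{1/2})^{2/3}$$
is finite. The symmetry in \eqref{hyp} shows that
$$\cF(\Lambda',\ell')\ll S\,\ell'^{-\alpha}\min(1,\Lambda'n^{1/2})^{-2/3}$$
in the larger range $\Lambda'\le n^{1/2}$, $\ell'\ge1$. For $\Lambda\le1\le\ell$, this range contains every term on the right of \eqref{recursion}. In those terms $\ell'\ge\ell n^{1/3}$ and $\Lambda/\Lambda'=s^3n^{-1/2}$. Therefore
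$$S\ll Sn^{-\alpha/3}\sum_{s\le n^{1/3}}s^{-1}\max(1,s^3n^{-1/2})^{2/3}\le Sn^{-\alpha/3}\sum_{s\le n^{1/3}}\big(s^{-1}+sn^{-1/3}\big)\ll Sn^{-\alpha/3}.$$
For large $n$ this forces $S=0$. Then $\mu(1,1,1,1)=0$, and so $\nu=0$.
\end{proof}

\section{The $L^4$ norm}\label{S7}
\begin{prop}\label{L4}
For $\varphi\in\cV_0$ we have $\|\Phi_R[f;\varphi]\|_4\ll R^{1/2+\varepsilon}$.
\end{prop}

The proof occupies this section. We fix a small $\kappa>0$, let $R_0$ be large, and put $\delta=R_0^{-\kappa}$. We will prove the bound $O(R_0^{1/2+15\kappa})$ at $R=R_0$.

\subsection{Localizing the frequency}
By a partition of unity, $\varphi$ is a sum of $O(\delta^{-1})$ functions
$$\varphi_0=\omega_0\big(\delta^{-1}(-iX'-r_0)\big)\varphi_1.$$
Here $r_0$ lies in a fixed compact subset of $(0,\infty)$, and $\omega_0$ and $\varphi_1$ lie in fixed bounded subsets of $C_c^\infty([-1,1])$ and $\cV$. Fix one such $\varphi_0$.

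Let $D$ denote a word of length $|D|$ in the operators $\delta^{-1}(X'-ir_0)$ and $\delta^4W$, with $W$ in our basis. By \eqref{commomega}, $\|D\varphi_0\|_\infty\ll_{|D|}1$. Put
$$\Phi_{R,D}[f]=\delta^{|D|/2}\Phi_R[f;D\varphi_0].$$
For $p=(x,z)$ and $\xi\in\br^2$ let $\gamma_\xi(p)=e^{i\xi\cdot p-|p|^2/2}$. Let $J=\lceil16/\kappa\rceil$, and define
$$\cA(R)=1+\max_{|D|\le J}\ \sup_{\xi}\ (1+|\xi|)^{-J}\|\Phi_{R,D}[\gamma_\xi]\|_4\qquad(\delta^{-5}\le R\le R_0).$$
By \eqref{sup} we have $\cA(R)\ll R^2$.

The inversion formula for the short-time Fourier transform writes $f$ as a constant times $\iint\langle f,\gamma_\xi(\cdot-p)\rangle\gamma_\xi(\cdot-p)\,dp\,d\xi$. Translations do not affect the $L^4$ norm, so
\begin{equation}\label{equi}
\|\Phi_{R,D}[f]\|_4\ll\|f\|_*\,\cA(R),\qquad\|f\|_*=\iint|\langle f,\gamma_\xi(\cdot-p)\rangle|(1+|\xi|)^Jdp\,d\xi.
\end{equation}
This holds for $|D|\le J$. By \eqref{sup} it also holds for $|D|=J+1$, because $\delta^{J/2}R^2\le1$. The norm $\|\cdot\|_*$ is continuous on the Schwartz space. It is therefore enough to prove that, for large $R_0$,
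\begin{equation}\label{goal}
\cA(R_0)\le R_0^{1/2+14\kappa}.
\end{equation}

\subsection{Approximate symmetries}
To the three elements $W=R^{-1}H$, $R^{-3}Y'$, $R^{-2}Y$ we attach, in this order, the operators
$$L_W=3ir_0x,\qquad ir_0z,\qquad z\partial_x-\tfrac32ir_0x^2.$$
In \eqref{dH}--\eqref{dY} write $X'=ir_0+\delta\cdot\delta^{-1}(X'-ir_0)$, and note that $R^{-1}\delta^{-4}\le\delta$. Each error term then carries a factor $\delta$ and lengthens $D$ by at most one letter. By \eqref{equi}, for $|D|\le J$,
\begin{equation}\label{approx}
\|W\Phi_{R,D}[f]-\Phi_{R,D}[L_Wf]\|_4\ll\delta^{1/2}\cA(R)\sum_j\|P_jf\|_*.
\end{equation}
Here the $P_j$ are finitely many fixed operators of order at most one with polynomial coefficients.

We claim that
\begin{equation}\label{atzero}
\cA(R)\le\max_{|D|\le J}\|\Phi_{R,D}[\gamma_0]\|_4+O\big(1+\delta^{1/4}\cA(R)\big).
\end{equation}
The frequencies $|\xi|>\delta^{-1/8}$ contribute $O(1)$ to $\cA(R)$, by \eqref{sup} and the choice of $J$. For any other $\xi$, let $W$ be the real linear combination of $R^{-1}H$ and $R^{-3}Y'$ with $L_W=i\xi\cdot p$. By \eqref{approx},
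$$\Big\|\frac d{ds}\,\pi(e^{-sW})\Phi_{R,D}[\gamma_{s\xi}]\Big\|_4\ll\delta^{1/2}(1+|\xi|)^{J+2}\cA(R)\qquad(0\le s\le1).$$
Integrating over $s$ proves \eqref{atzero}.

\subsection{Passing to a limit}
Suppose that \eqref{goal} fails along a sequence with $R_0\to\infty$; the function $\varphi_0$ may vary along the sequence. Choose $R\in[\delta^{-5},R_0]$ at which $\cA(R)R^{-1/2-\kappa}$ is at least half its supremum. Then $R^2\gg\cA(R)\ge\frac12R_0^{13\kappa}$, so $R\delta^5\to\infty$. Hence for each fixed $k\ge1$ we eventually have
\begin{equation}\label{peak}
\cA(R/k)\le2k^{-1/2-\kappa}\cA(R).
\end{equation}

By \eqref{atzero} we can choose $D$ so that $\Phi[f]:=\Phi_{R,D}[f]/\cA(R)$ satisfies $\|\Phi[\gamma_0]\|_4\ge1/2$. Put $\gamma^{(k)}(x,z)=k^2\gamma_0(kx,k^3z)$. Then $\Phi_R[\gamma^{(k)};\cdot\,]=\Phi_{R/k}[\gamma_0;\cdot\,]$, and \eqref{peak} gives
\begin{equation}\label{sizes}
\|\Phi[\gamma^{(1)}]\|_4^4\ge\tfrac1{16},\qquad\|\Phi[\gamma^{(k)}]\|_4^4\le16k^{-2-4\kappa}.
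\end{equation}

Write $\Phi[f](g)=\int f(p)\,\Xi_g(p)\,dp$, and consider the functions
$$(p_1,p_2,p_3,p_4)\longmapsto\int_\cX\Xi_g(p_1)\overline{\Xi_g(p_2)}\,\overline{\Xi_g(p_3)}\,\Xi_g(p_4)\,dg.$$
By \eqref{equi}, H\"older's inequality and the kernel theorem, they form a bounded sequence of tempered distributions. After passing to a subsequence, they converge to a distribution $\cK$, and $r_0$ converges to some $r>0$. Writing $p_j=(x_j,z_j)$, we have:
\begin{enumerate}
\item[(i)] $\cK$ is invariant under simultaneous translation of the $p_j$.
\item[(ii)] $\cK$ is symmetric in $p_2$ and $p_3$.
\item[(iii)] $\cK$ is non-negative on test functions $h(p_1,p_2)\overline{h(p_3,p_4)}$.
\item[(iv)] $(p_1-p_2-p_3+p_4)\cK=0$.
\item[(v)] $\cK$ vanishes on the image of $\sum_jz_j\partial_{x_j}-\frac32ir(x_1^2-x_2^2-x_3^2+x_4^2)$.
\end{enumerate}
The first three properties hold before the limit is taken. For the last two, start from
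$$\int_\cX W\big(\Phi[f_1]\overline{\Phi[f_2]}\,\overline{\Phi[f_3]}\,\Phi[f_4]\big)=0.$$
Apply the product rule and \eqref{approx}, whose error is now $O(\delta^{1/2})$ and tends to zero.

\subsection{The limiting measure}
For a test function $\Upsilon$ on $(\br^2)^4$ and $a,b,\beta\in\br^2$ put
\begin{align*}
\Upsilon^\flat(a,b)&=\int\Upsilon\Big(p+\frac{a+b}2,\ p+\frac{b-a}2,\ p+\frac{a-b}2,\ p-\frac{a+b}2\Big)dp,\\
\Upsilon^\sharp(a,\beta)&=\int\Upsilon^\flat(a,b)e^{i\beta\cdot b}\,db.
\end{align*}
By (i) and (iv) there is a tempered distribution $\nu$ on $\br^4$ with $\cK(\Upsilon)=\nu(\Upsilon^\sharp)$. We use the coordinates $(\zeta_0,\zeta_1,\zeta_2,\zeta_3)=(\beta_2,\beta_1,a_1,a_2)$ and check the hypotheses of Lemma \ref{measure}.

For the test function in (iii) we have
\begin{equation}\label{square}
\Upsilon^\sharp(a,\beta)=\Big|\int h\Big(p+\frac a2,p-\frac a2\Big)e^{i\beta\cdot p}dp\Big|^2.
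\end{equation}
Thus $\nu$ is non-negative on the squared modulus of every Schwartz function, and so it is a positive measure.

The operator in (v) acts on $\Upsilon^\flat$ as $a_2\partial_{a_1}+b_2\partial_{b_1}-3ira_1b_1$. It therefore acts on $\Upsilon^\sharp$ as the vector field
$$a_2\partial_{a_1}-\beta_1\partial_{\beta_2}-3ra_1\partial_{\beta_1}.$$
Hence $\nu$ is invariant under the flow \eqref{flow}.

By (ii), $\cK(\Upsilon)$ does not change when $a$ and $b$ are exchanged in $\Upsilon^\flat$. If $\Upsilon^\sharp$ is the Gaussian defining $\mu(w)$, then
$$\Upsilon^\flat(a,b)=\frac{w_0w_1}{2\pi}\exp\Big(-\frac12\Big(w_0^2b_2^2+w_1^2b_1^2+\frac{a_1^2}{w_2^2}+\frac{a_2^2}{w_3^2}\Big)\Big).$$
Exchanging $a$ and $b$ and taking the Fourier transform in $b$ gives \eqref{selfdual}.

Finally take $h=\gamma^{(k)}\otimes\gamma^{(k)}$ in \eqref{square}. We find that $\|\Phi[\gamma^{(k)}]\|_4^4$ tends to $\pi^2\mu(k^3,k,k^{-1},k^{-3})$. By \eqref{sizes}, the measure $\nu$ is non-zero and satisfies \eqref{decay} with $\alpha=2\kappa$. This contradicts Lemma \ref{measure}. So \eqref{goal} holds, and Proposition \ref{L4} is proved.\qed

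\section{Restriction to closed orbits}\label{S8}
\subsection{Thickened orbits}
Let $\Omega$ be the set of lower unipotent matrices $v$ with
$$|v_1+v_2|\le R^{-1/2},\qquad|v_1-v_2|\le R^{-3/2},\qquad|v_3|\le1.$$
Its volume is $\asymp R^{-2}$. We write $\mathbb E_\Omega$ for the average over $v\in\Omega$.

\begin{lemma}\label{variance}
Let $\mathsf A_0\subset\mathsf A$ be a fixed compact set. For all $a\in\mathsf A$ and all bounded measurable $\Psi\ge0$ on $\cX$,
$$\int_{\mathsf A_0}\mathbb E_\Omega\Psi_U(abv)\,db\ll\|\Psi\|_1+\|\Psi\|_2\Big(R\frac{a_1}{a_3}+R^{1/4}\big(a_1^{3/2}+a_3^{-3/2}\big)+\Big(\frac{a_1}{a_3}\Big)^{1/2}\log2R\Big).$$
\end{lemma}

\begin{proof}
Majorize the indicator function of $\mathsf A_0$ by some $\eta\in C_c^\infty(\mathsf A)$. The map $(b,v)\mapsto Uabv$ is a diffeomorphism onto an open subset of $U\backslash G$. So there is a function $\Theta$ as in Lemma \ref{parseval} such that
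$$\int\eta(b)\,\mathbb E_\Omega\Psi_U(abv)\,db=\langle\Psi,\Theta\rangle$$
for every locally bounded $\Psi$. Clearly $\int_\cX\Theta\ll1$, so it remains to bound $\|\Theta-\int_\cX\Theta\|_2$.

We insert \eqref{ct1} and \eqref{ct2} into Lemma \ref{parseval}, with $\|\ff\|=1$. The integral over $b$ decays rapidly in $\lambda$ and $s$, while $\zeta(s-1)/\zeta(s)$ grows at most polynomially. Thus we need only bound the averages over $\Omega$.

By Cauchy's inequality, each term of \eqref{ct1} contributes $O(Ra_1/a_3)$.

At $g=av$, the first and last terms of \eqref{ct2} have absolute values
$$a_3^{-3/2}|\ff(v_3,v_2,1)|,\qquad a_1^{3/2}|\ff^*(1,-v_1,v_1v_2-v_3)|.$$
Under $\mathbb E_\Omega$, the pairs $(v_3,v_2)$ and $(v_1,v_1v_2-v_3)$ have densities bounded by $O(R^{1/2})$. These densities therefore have $L^2$ norm $O(R^{1/4})$. This gives the middle term of the lemma.

The remaining integral in \eqref{ct2} has absolute value at most
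$$\Big(\frac{a_1}{a_3}\Big)^{1/2}\int_\br|\ff(v_1+yv_3,1+yv_2,y)|\,dy.$$
Substitute $q=v_2+1/y$ for $y$ and $p=v_3+v_1/y$ for $v_3$. By homogeneity, the average of the last integral is at most $\iint|\ff(p,q,1)|K(p,q)\,dp\,dq$, where
$$K(p,q)=\mathbb E_\Omega\big(|q-v_2|^{-1/2}\,\mathbf 1_{|p-v_1(q-v_2)|\le1}\big).$$
For $|q|\le2$ we have $K\ll\min(|q|^{-1/2},R^{1/4})\mathbf 1_{|p|\le4}$. For $|q|>2$ we have
$$\int K(p,q)\,dp\ll|q|^{-1/2},\qquad K(p,q)\ll|q|^{-1/2}\min(1,R^{1/2}/|q|).$$
Hence $\iint K^2\ll\log2R$, and Cauchy's inequality completes the proof.
\end{proof}

\subsection{Mean square on the orbits}
From now on put
\begin{equation}\label{defa}
a=N^{1/3}\diag(1/C,\,C/N,\,1),\qquad t_\theta=\exp(\theta H/3).
\end{equation}

\begin{lemma}\label{orbit}
Fix $\phi\in\cV$, $\omega\in C_c^\infty(0,\infty)$, a Schwartz function $f$ and $\theta_0>0$. Put $\Phi^\theta=\Phi_R[f;\omega(-iX')\pi(t_\theta^{-1})\phi]$. If $R^5\le C$ and $R^7\le N\le C^{8/5}$, then
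$$\int_{-\theta_0}^{\theta_0}\int_{U(\bz)\backslash U}|\Phi^\theta(uat_\theta)|^2\,du\,d\theta\ll R^\varepsilon.$$
\end{lemma}

\begin{proof}
Let $a_R=\diag(R^{3/2},1,R^{-3/2})$ and $\tilde\Phi^\theta=\pi(a_R^{-1})\Phi^\theta$. Conjugating Lemma \ref{deriv} by $a_R$, we see that each of
$$H',\qquad R^{-1/2}Y,\qquad R^{-3/2}Y',\qquad Z'$$
maps a function $\pi(a_R^{-1})\Phi_R[f';\varphi']$, with $\varphi'\in\cV_0$, to a bounded linear combination of such functions.

Apply the elementary inequality
$$|h(g)|^2\ll\int_0^{1/4}\big(|h(ge^{sW})|^2+|Wh(ge^{sW})|^2\big)ds$$
with these four elements $W$ in the order given. The product of the last three exponentials runs through a subset of $\Omega$ of comparable volume, with constant Jacobian. Apply the same inequality also in the parameter $\theta$, on the whole interval $[-\theta_0,\theta_0]$. We obtain
$$|\tilde\Phi^\theta(g)|^2\ll\int_0^{1}\mathbb E_\Omega\Psi(ge^{sH'}v)\,ds.$$
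Here $\Psi$ does not depend on $\theta$. It is an integral over $[-\theta_0,\theta_0]$ of a finite sum of functions $|\pi(a_R^{-1})\Phi_R[f';\varphi']|^2$. Lemma \ref{L2} and Proposition \ref{L4} give
$$\|\Psi\|_1\ll1,\qquad\|\Psi\|_2\ll R^{1+\varepsilon}.$$

Now $\Phi^\theta(uat_\theta)=\tilde\Phi^\theta(uaa_Rt_\theta)$. We apply Lemma \ref{variance} at the point $aa_R$, with $b=t_\theta e^{sH'}$. The outer entries of $aa_R$ are $N^{1/3}R^{3/2}/C$ and $N^{1/3}R^{-3/2}$. So the integral in the statement is
$$\ll1+R^\varepsilon\Big(\frac{R^5}C+\Big(\frac{R^7N}{C^3}\Big)^{1/2}+\Big(\frac{R^7}N\Big)^{1/2}+\Big(\frac{R^5}C\Big)^{1/2}\Big)\ll R^\varepsilon.\qedhere$$
\end{proof}

\section{From Dirichlet polynomials to unipotent averages}\label{S9}
\begin{prop}\label{poly}
Let $T\ge\max(Q,2)$ and $1\le N\le C^{8/5}$. Then $\cM(N)\ll C^\varepsilon(Q^2T+C^{7/5})$.
\end{prop}

Put $R=\min(T^{1/3},C^{1/5})$. If $N\le R^7$, the proposition follows from \eqref{LS}. We assume for the rest of the section that $N>R^7$.

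\subsection{Choice of the vector}
Take $V_1\in C_c^\infty(\br)$ equal to $1$ on $[-1,1]$, and $V_2\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/4,60]$. By Lemma \ref{kirillov} there is a smooth vector $\phi$ with
$$W_\phi(\diag(h,1))=e(h_{12}/h_{22})\,(\det h)\,V(\det h)\,V_1(h_{21})\,V_2(h_{22}).$$
It lies in $\cV$ and does not depend on $Q$, $T$ or $N$.

Let $a$ be as in \eqref{defa}. We expand $\phi(u(x,y,z)a)$ by \eqref{fourier}. If $\gamma$ has bottom row $(q,n)$, the corresponding term depends on $y$ and $z$ through the factor $e(l(qz+ny))$. For $l=1$ and $q>0$, the matrix $h$ in that term has
$$h_{21}=\frac qC,\qquad h_{22}=\eta:=\frac{(qx+n)C}N,\qquad\det h=\frac mN,\qquad\frac{h_{12}}{h_{22}}\equiv\frac{m\bar n}q-\frac{mC}{Nq\eta}\pmod1.$$

Let $\mathcal H\subset L^2(U(\bz)\backslash U)$ be the space of functions
$$\sum_{Q\le q\le2Q}\ \sum_{(n,q)=1}e(qz+ny)\,\psi_{q,n}(\eta),$$
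where $\psi_{q,n}$ depends only on $n$ modulo $q$. The squared norm of such a function is $\sum_q\frac N{qC}\sum_{n\bmod q}\int|\psi_{q,n}|^2d\eta$. The orthogonal projection $\psi$ of $u\mapsto\phi(ua)$ to $\mathcal H$ has components
\begin{equation}\label{psi}
\psi_{q,n}(\eta)=\frac{V_2(\eta)}N\sum_mA(1,m)V\Big(\frac mN\Big)e\Big(\frac{m\bar n}q-\frac{mC}{Nq\eta}\Big).
\end{equation}

\begin{lemma}\label{Mpsi}
We have $\cM(N)\ll C^2\|\psi\|^2+1$.
\end{lemma}

\begin{proof}
Put $b_m=A(1,m)\chi(m)V(m/N)$. We pass from additive to primitive multiplicative characters by Gauss sums, and substitute $\tau=Q/(q\eta)$. This gives
$$\|\psi\|^2\gg\frac1{NQC}\sum_{Q\le q\le2Q}\ \sumstar_{\chi\bmod q}\int_{1/60}^2\Big|\sum_mb_me\Big(-\frac{\tau Tm}N\Big)\Big|^2d\tau.$$

Let $w$ be smooth, supported in $[1/60,2]$ and equal to $1$ on $[1/30,1]$. For $T/2\le t\le3T$ and $N/2\le m\le2N$ we have, up to a negligible error,
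$$\int_0^\infty w(\tau)e\Big(-\frac{\tau Tm}N\Big)\tau^{it}\frac{d\tau}\tau=\Big(\frac{2\pi Tm}N\Big)^{-it}\Gamma(it)e^{\pi t/2}.$$
Indeed, the right side is the regularized integral without $w$, and the stationary point lies in $[1/(8\pi),3/\pi]$, away from the support of $1-w$. Since $|\Gamma(it)|e^{\pi t/2}\asymp T^{-1/2}$, Plancherel's formula for the Mellin transform gives
$$\int_{T/2}^{3T}|D_N(\chi,t)|^2dt\ll T\int_{1/60}^2\Big|\sum_mb_me\Big(-\frac{\tau Tm}N\Big)\Big|^2d\tau,$$
again up to a negligible error. Now sum over $q$ and $\chi$.
\end{proof}

\subsection{Decomposition into directions}
\begin{lemma}\label{psibound}
We have $\|\psi\|^2\ll R^{-3+\varepsilon}$.
\end{lemma}

\begin{proof}
Right translation by $U$ preserves the orbit $\Gamma Ua$. It acts unitarily on $L^2(U(\bz)\backslash U)$ and commutes with the projection to $\mathcal H$. Put $\hbar=q/C\asymp1/T$. On the component $\psi_{q,n}$ we have
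$$E_{12}=\hbar\,\partial_\eta,\qquad E_{23}=2\pi i\eta,\qquad Z=2\pi i\hbar.$$
Consider the self-adjoint operators
\begin{align*}
P_\theta&=-i\,\mathrm{Ad}(t_\theta)X=-i(e^\theta E_{12}-e^{-\theta}E_{23}),\\
P'_\theta&=-i\,\mathrm{Ad}(t_\theta)X'=-i(e^\theta E_{12}+e^{-\theta}E_{23}).
\end{align*}
Then $\partial_\theta P_\theta=P_\theta'$, and $[P_\theta,P'_\theta]$ is central.

We first locate the spectrum of $\psi$. By \eqref{psi}, each $\psi_{q,n}$ is a linear combination of the functions $V_2(\eta)e(-\mu/(\hbar\eta))$ with $\mu\in[1/2,2]$, and the coefficients have total size $T^{O(1)}$. The generalized eigenfunctions of $P_\theta$ (upper sign) and $P'_\theta$ (lower sign) with eigenvalue $2\pi\rho$ are
$$e\Big(\frac{\rho\eta\pm e^{-\theta}\eta^2/2}{e^\theta\hbar}\Big).$$
Let $\theta$ be bounded. Integration by parts shows that the spectral measure of $\psi$, even with a polynomial weight, is negligible outside any fixed neighbourhood of the set
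\begin{equation}\label{spec}
\big\{2\pi(e^\theta\mu\eta^{-2}\mp e^{-\theta}\eta):\ \mu\in[1/2,2],\ \eta\in\operatorname{supp}V_2\big\}.
\end{equation}

Fix $\theta_0$ so large that, with the upper sign, this set lies in $[2,\infty)$ for $\theta=\theta_0$ and in $(-\infty,-2]$ for $\theta=-\theta_0$. Fix a real $g\in C_c^\infty(-1,1)$ with $\int g^2=1$, and put $\mathcal G(s)=\int_{-\infty}^sg^2$. Since the commutator is central,
$$\partial_\theta\,\mathcal G(RP_\theta)=\frac R2\big(P'_\theta\,g(RP_\theta)^2+g(RP_\theta)^2P'_\theta\big).$$
Up to negligible errors, $\mathcal G(RP_{\theta_0})\psi=\psi$ and $\mathcal G(RP_{-\theta_0})\psi=0$. Integrating over $\theta$, we obtain
\begin{equation}\label{resolve}
\|\psi\|^2\le R\int_{-\theta_0}^{\theta_0}\big(\|g(RP_\theta)\psi\|^2+\|g(RP_\theta)P'_\theta\psi\|^2\big)d\theta+O(T^{-10}).
\end{equation}

With the lower sign and $|\theta|\le\theta_0$, the sets \eqref{spec} lie in a fixed compact subset of $(0,\infty)$. Choose $\omega_0\in C_c^\infty(0,\infty)$ equal to $1$ near this subset, and put $\omega_1(r)=r\omega_0(r)$. In \eqref{resolve} we may replace $\psi$ and $P'_\theta\psi$ by $\omega_0(P'_\theta)\psi$ and $\omega_1(P'_\theta)\psi$, at a negligible cost.

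Choose also $g_1\in C_c^\infty(\br)$ equal to $1$ on $[0,4\pi]$. Since $R^3\le T$, the operator $g_1(-iR^3Z)$ is the identity on $\mathcal H$. Define the Schwartz function $f$ by
$$\iint f(x,z)e^{i(xs+zs')}dx\,dz=g(s)g_1(s').$$
Then $g(RP_\theta)\omega_j(P'_\theta)\psi$ is the projection to $\mathcal H$ of the function
$$u\longmapsto R^{-2}\,\Phi_R\big[f;\omega_j(-iX')\pi(t_\theta^{-1})\phi\big](uat_\theta).$$
By Lemma \ref{orbit}, the right side of \eqref{resolve} is $O(R\cdot R^{-4}\cdot R^\varepsilon)$.
\end{proof}

Lemmas \ref{Mpsi} and \ref{psibound} give $\cM(N)\ll C^{2+\varepsilon}R^{-3}$. Since $C^2R^{-3}=\max(Q^2T,C^{7/5})$, this proves Proposition \ref{poly}.\qed

\section{Proof of Theorem \ref{main}}
If $\tilde F$ is the dual form, then $|L(F\otimes\chi,1/2-it)|=|L(\tilde F\otimes\bar\chi,1/2+it)|$. So it suffices to treat $t\ge0$.

Split the moduli into dyadic ranges $Q_1\le q\le2Q_1$ with $Q_1\le Q$. By \eqref{trivial}, the heights $t\le\min(T,2Q_1)$ contribute $O((Q^2T)^{1+\varepsilon})$. Split the remaining heights into dyadic ranges $T_1\le t\le2T_1$ with $2Q_1\le T_1\le T$. By Lemma \ref{afe} and Proposition \ref{poly}, applied with $(Q_1,T_1)$ in place of $(Q,T)$, each pair of ranges contributes
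$$\ll(Q_1T_1)^\varepsilon\big(Q_1^2T_1+(Q_1T_1)^{7/5}\big).$$
Summing over $Q_1$ and $T_1$ proves the theorem.\qed

\end{document}
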